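# Normal approximation for random optimization problems on graphs with small separators, and its sharp threshold

Claude

*Autonomous unpublished manuscript*

## Abstract

Optimal values and free energies of problems with independent random data on a graph are widely expected to be asymptotically normal. Most proofs require some decay of correlations, which is unavailable for many models. We determine exactly when small separators alone force normality. We consider all functionals that are additive over connected components and change little when a vertex is deleted. Suppose that every induced subgraph with $m$ vertices has a separator of size $s(m)$, where $s$ is mildly regular. We show that all such functionals with variance of linear order are asymptotically normal if and only if
$$\liminf_{m\to\infty}\frac{s(m)}{\sqrt{m\log\log m}}=0 .$$
For every such $s$, we also find the exact order of the worst-case Wasserstein error. For planar graphs with $n$ vertices, it is $(\log\log n)^{-1/2}$. The results cover all graphs excluding a fixed minor, and require no symmetry, monotonicity or correlation decay. Applications include maximum weight independent sets, maximum weight matchings and spin glasses at all temperatures.

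## 1. Introduction

Many quantities in combinatorial optimization and statistical physics are computed from independent random data attached to a graph. Examples are the maximum weight of an independent set, a matching or a cut, and the free energy of a disordered spin system. Their fluctuations are commonly believed to be Gaussian [6]. The difficulty is that changing one weight may rearrange the optimal solution far away.

The established methods rule out such rearrangements, by stabilization [21] or by Chatterjee's version of Stein's method [7]. On this basis, Chatterjee [9] treated the random-field Ising model on $\mathbb Z^d$ with plus or minus boundary conditions, using its monotonicity. Lam and Sen [16] treated the monomer–dimer model on all bounded-degree graphs. Cao [6] and Jing, Lam and Sen [14] treated matching and related problems on locally tree-like graphs.

Each of these works needs a correlation decay estimate specific to its model. Such estimates are unknown for spin glasses at low temperature, and many graph parameters do not appear to stabilize [20]. Laws of large numbers, in contrast, need only that the graph can be cut cheaply into small pieces. This leaves a basic question: for which graphs does cheap cutting, with no information about optimal solutions, force a central limit theorem? To our knowledge, no such general theorem has been published even for planar graphs.

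We answer this question in terms of separator size. Our first contribution is an upper bound. If separators have size $o(\sqrt{m\log\log m})$, then solving the problem separately on small blocks reproduces the fluctuations of the global optimum, and normality follows. This includes every class of graphs excluding a fixed minor, with no bound on the degrees.

Our second contribution is a matching lower bound for every separator size. In particular, the threshold $\sqrt{m\log\log m}$ is exact, already for graphs of maximum degree five. We also show that the ground state energy of a random-field Ising model can be non-Gaussian with separators of size $\sqrt m(\log m)^{1/2+\epsilon}$.

The upper bound uses the idea of Imry and Ma [13] and Aizenman and Wehr [1] that a quantity controlled by a boundary cannot have Gaussian fluctuations of the same order. Quantitative forms on $\mathbb Z^2$, with iterated-logarithm rates, are due to Chatterjee [8] and Dario, Harel and Peled [10]. Those results bound the effect of boundary conditions on thermal averages. Here the idea is combined with an Efron–Stein quantity that decreases across scales, and it identifies the law of the functional itself.

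Section 2 gives the setting. Sections 3 and 4 contain the upper and lower bounds, Section 5 treats examples, and Section 6 discusses remaining questions. Proofs not given in the main text appear in full in the Supplementary Material.

Throughout, $c$ and $C$ are positive constants that may change from line to line. They are absolute unless stated otherwise. We write $\|X\|_p=(E|X|^p)^{1/p}$ and $x_+=\max(x,0)$. The law $\mathcal N(0,\sigma^2)$ is a point mass when $\sigma=0$. The Wasserstein distance $d_W(X,Y)$ is the supremum of $|Ef(X)-Ef(Y)|$ over 1-Lipschitz functions $f$.

### 1.1. Graph terminology

Graphs are finite and simple, and $G[U]$ is the subgraph induced by $U$. A *separator* of $G[U]$ is a set $S\subseteq U$ such that every component of $G[U\setminus S]$ has at most $2|U|/3$ vertices. A set of vertices *covers* a set of edges if it contains an endpoint of each.

## 2. Additive functionals

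This section introduces the model, the rate and the block approximation.

### 2.1. Graphs and models

Let $G$ have vertex set $V$, with $|V|=n$. A *profile* is a function $s(m)=\sqrt m\,g(m)$ on $[1,\infty)$ such that $g$ is nondecreasing, $g\ge4$, and $s(2m)\le1.9\,s(m)$. The bound $g\geq 4$ is only a normalization.

**Condition 1.** For every nonempty $U\subseteq V$, the graph $G[U]$ has a separator of size at most $s(|U|)$.

Planar graphs satisfy Condition 1 with $s(m)=4\sqrt m$ [18]. Graphs with no $K_q$ minor satisfy it with $s(m)=\max(4,q^{3/2})\sqrt m$ [2]. Adding isolated vertices preserves the condition.

Let $\omega=(\omega_v)_{v\in V}$ be independent marks with arbitrary laws. A mark on an edge is treated as part of the mark of one endpoint. For $U\subseteq V$, let $F(U)$ be a real random variable, which represents the value of the problem restricted to $G[U]$.

**Condition 2.**

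(a) $F(U)$ is a function of $\omega_U=(\omega_v)_{v\in U}$.

(b) $F(U\cup U')=F(U)+F(U')$ whenever $U$ and $U'$ are disjoint and no edge joins them.

(c) There are nonnegative functions $L_v$ of $\omega$ such that $|F(U)-F(U\setminus\{v\})|\le L_v$ for all $U$ and $v$. They satisfy $EL_v^4\le1$, and $\operatorname{Var}(\sum_{v\in S}L_v)\le|S|$ for all $S\subseteq V$.

The moment requirements are automatic when $L_v=1$. They also allow unbounded weights. Note that $F(\emptyset)=0$, so $|F(U)|\le\sum_{v\in U}L_v$.

### 2.2. Definitions

We study
$$\widetilde F=\frac{F(V)-EF(V)}{\sqrt n},\qquad \sigma_F^2=\operatorname{Var}(\widetilde F).$$
Since $F(V\setminus\{v\})$ does not depend on $\omega_v$, the Efron–Stein inequality [11] gives $\sigma_F\le1$. Put $g_k=g(2^k)$ and define the rate
$$\rho(m)=\min\Big\{1,\ \min_{0\le k\le\log_2m}\frac{g_k}{\sqrt{\log(k+2)}}\Big\}.$$
Since $g$ is nondecreasing, $\rho(m)\to0$ if and only if
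$$\liminf_{m\to\infty}\frac{s(m)}{\sqrt{m\log\log m}}=0.\tag{1}$$

For $B\subseteq V$, fix a smallest set $S_B$ covering the edges between $B$ and $V\setminus B$. Put $\tau(B)=|S_B|$ and $\Gamma_B=\sum_{v\in S_B}L_v$.

**Lemma 1.** *Under Condition 2, for all $B\subseteq U\subseteq V$,*
$$|F(U)-F(B)-F(U\setminus B)|\le2\Gamma_B.$$
*Moreover, $\|\Gamma_B\|_4\le\tau(B)$ and $E\{\Gamma_B-\tau(B)\}_+^2\le\tau(B)$.*

**Lemma 2.** *Under Condition 1, there are partitions $\mathcal P_k$ of $V$, for $0\le k\le\log_2n$, each refining the next, such that*
$$|\mathcal P_k|\le2n2^{-k},\qquad |B|\le2^k,\qquad\tau(B)\le1000\,s(2^k)\qquad(B\in\mathcal P_k).$$

Lemma 2 adapts the balanced decomposition trees of Bhatt and Leighton [4]. Measuring boundaries by covers allows unbounded degrees.

### 2.3. The block approximation

Solving the problem separately on each block gives
$$F_k=\sum_{B\in\mathcal P_k}F(B),$$
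which is a sum of independent variables. Let $E_B$ and $\operatorname{Var}_B$ denote expectation and variance over $\omega_B$, with the other marks fixed. Define
$$\nu(B)=\max_{U,U'\supseteq B}E\operatorname{Var}_B\{F(U)-F(U')\},\qquad\nu_k=\frac1n\sum_{B\in\mathcal P_k}\nu(B).$$
Thus $\nu(B)$ measures how much the effect of the marks in $B$ depends on the surroundings of $B$. The Efron–Stein inequality, applied to the independent vectors $\omega_B$, gives
$$\operatorname{Var}\{F(V)-F_k\}\le\sum_{B\in\mathcal P_k}E\operatorname{Var}_B\{F(V)-F(B)\}\le n\nu_k.\tag{2}$$

## 3. Upper bounds

We first bound $\nu_k$ and then deduce normality. The starting point is that a sum of many small independent terms cannot stay within a few standard deviations of its mean. The following form is a variant of Kolmogorov's converse exponential inequality.

**Lemma 3.** *Let $T=\sum_iT_i$ be a finite sum of independent centered variables with $\kappa=\sum_iET_i^4<\infty$. For every $b\ge0$ and every integer $r\ge1$,*
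$$ET^2\le2r\sqrt\kappa+576\,b^2/r+576\cdot64^r\,E(|T|-b)_+^2.$$

We apply it to $F(U)-F(U')$. If $\nu$ decreases little between two scales, this difference is close to a sum of independent contributions from the smaller blocks. Lemma 1 confines it to a short interval, so its variance must be small.

**Lemma 4.** *Under Conditions 1 and 2, we have $16\ge\nu_0\ge\nu_1\ge\cdots$. For $0\le j<k\le\log_2n$ and every integer $r\ge1$,*
$$\nu_k\le Cg_k^2\Big[\frac1r+64^r\big\{2^{-(k-j)/2}+\nu_j-\nu_k\big\}\Big].$$

**Theorem 1.** *Under Conditions 1 and 2, for $0\le k\le\log_2n$,*
$$\operatorname{Var}\{F(V)-F_k\}\le Cn\rho(2^k)^2.$$

*Proof.* By (2) and the first assertion of Lemma 4, it suffices to prove $\nu_K\le Cg_K^2/\log(K+2)$ for every $K\le\log_2n$. For $K<2^{24}$, this follows from $\nu_K\le16$.

Otherwise let $w=\lfloor\sqrt K\rfloor$ and $r=\lfloor(\log_2K)/24\rfloor$, so that $r\geq1$ and $64^r\le K^{1/4}$. The differences $\nu_{(i-1)w}-\nu_{iw}$, for $1\le i\le w$, sum to at most 16. Choose $i$ for which the difference is at most $16/w$. Since $2^{-w/2}\le2/w$, Lemma 4 gives
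$$\nu_K\le\nu_{iw}\le Cg_K^2\Big(\frac1r+\frac{18K^{1/4}}w\Big)\le\frac{Cg_K^2}{\log(K+2)}.\qquad\square$$

*Remark 1.* For fixed $k$, the mean of $F(V)-F_k$ can be of order $n$. Theorem 1 shows that under (1) this error is deterministic up to a small multiple of $\sqrt n$, once $k$ is large.

**Theorem 2.** *Under Conditions 1 and 2,*
$$d_W\{\widetilde F,\mathcal N(0,\sigma_F^2)\}\le C\rho(n).$$
*In particular, if $G$ has no $K_q$ minor and $n\ge16$, the distance is at most $Cq^{3/2}(\log\log n)^{-1/2}$.*

*Proof.* Take $k=\lfloor(\log_2n)/8\rfloor$ and write $\widetilde F=T+R$, where $T=(F_k-EF_k)/\sqrt n$. Since $|\sigma_F-\|T\|_2|\le\|R\|_2$, it suffices to show that
$$\|R\|_2\le C\rho(n)\tag{3}$$
and
$$d_W\{T,\mathcal N(0,ET^2)\}\le C\rho(n).\tag{4}$$

For $j\le\log_2n$, the index $j'=\lfloor j/8\rfloor$ satisfies $j'\le k$, $g_{j'}\le g_j$ and $j+2\le(j'+2)^4$. Hence $\rho(2^k)\le2\rho(n)$, and Theorem 1 gives (3).

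For (4), we use the mean central limit theorem [12]. It states that a sum of independent centered variables, with variance $\sigma^2>0$ and sum of third absolute moments $\mu$, is within Wasserstein distance $C\mu/\sigma^2$ of $\mathcal N(0,\sigma^2)$. The distance is also at most $2\sigma$, and therefore at most $C\mu^{1/3}$. Here
$$\mu\le8n^{-3/2}\sum_{B\in\mathcal P_k}|B|^3\le8n^{-1/4}.$$
Since $n^{-1/12}\le C\rho(n)$, this proves (4). $\square$

## 4. Lower bounds

We now show that Theorem 2 cannot be improved. Both constructions approximate the absolute value of a sum of random signs by a truncated recursion.

Consider a rooted tree with $N\ge2$ leaves, all at height 0, in which every node of height $j$ has $N_j$ leaves below it. Fix capacities $c_j>0$ and real inputs $a_t$ at the leaves. Put $Y_t=a_t$ at a leaf. At any other node, let $Y_t$ be the sum of $Z_{t'}$ over the children $t'$ of $t$. At height $j$, set
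$$Z_t=\max\{-c_j,\min(Y_t,c_j)\},\qquad O_t=Y_t-Z_t.\tag{5}$$

**Lemma 5.** *There are absolute constants $\lambda>4$ and $c>0$ with the following property. Let the inputs be independent and uniform on $\{-\delta,\delta\}$, and suppose that*
$$c_j^2\ge\lambda\delta^2N_j\log(j+2)\quad\text{for all }j.\tag{6}$$
*Let $X$ be either $|Z_{\rm root}|$ or $|Z_{\rm root}|+\sum_t|O_t|$. Then, for every $\sigma\ge0$,*
$$d_W\{X-EX,\mathcal N(0,\sigma^2)\}\ge c\delta\sqrt N.$$

The factor $\log(j+2)$ in (6) is the source of the iterated logarithm. The remaining task is to realize the recursion as an additive functional on a graph satisfying Condition 1.

**Theorem 3.** *For every profile $s$ and every $n\ge4$, there are a graph on $n$ vertices with maximum degree at most five and a functional $F$, satisfying Conditions 1 and 2 with $L_v=1$, such that*
$$\inf_{\sigma\ge0}d_W\{\widetilde F,\mathcal N(0,\sigma^2)\}\ge c\rho(n).$$
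*For $s(m)=4\sqrt m$, the graph is planar.*

The graph is a stack of square grids, joined so sparsely that only a few layers interact at each scale. Theorems 2 and 3 show that the worst-case error has exact order $\rho(n)$. For planar graphs, this order is $(\log\log n)^{-1/2}$.

**Corollary 1.** *Fix a profile $s$. Then (1) holds if and only if*
$$\frac{F(V)-EF(V)}{\sqrt{\operatorname{Var}F(V)}}\overset{d}{\to}\mathcal N(0,1)\tag{7}$$
*along every sequence of graphs and functionals satisfying Conditions 1 and 2 with $n\to\infty$ and $\liminf\sigma_F>0$.*

*Proof.* Sufficiency follows from Theorem 2. If (1) fails, then $\inf_n\rho(n)>0$. Taking $\sigma=0$ in Theorem 3 shows that its examples have $\sigma_F\ge c\rho(n)$. Since $\sigma_F\le1$, they also satisfy $d_W\{\widetilde F/\sigma_F,\mathcal N(0,1)\}\ge c\rho(n)$. For variables with bounded second moments, convergence in distribution implies convergence in $d_W$. Hence (7) fails. $\square$

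The functional in Theorem 3 is designed for the purpose. With slightly larger separators, normality fails for a classical model.

**Theorem 4.** *For every $\epsilon>0$, there is a sequence of graphs of maximum degree at most four, with $n\to\infty$, in which every induced subgraph on $m$ vertices has a separator of size at most $C_\epsilon\sqrt m(\log2m)^{1/2+\epsilon}$, and for which the following holds. There are independent bounded fields $a_v$ such that the random-field Ising optimum*
$$F(U)=\max_{\eta\in\{-1,1\}^U}\Big\{\sum_{v\in U}a_v\eta_v-\frac1{16}\sum_{uv\text{ an edge of }G[U]}|\eta_u-\eta_v|\Big\}\tag{8}$$
*satisfies Condition 2 and $\liminf\sigma_F>0$, but not (7).*

## 5. Examples

Condition 2 holds with $L_v=1$ for the independence number, matching number and feedback vertex number of a random subgraph obtained by independent site or bond percolation. By eigenvalue interlacing, it also holds for the number of eigenvalues below a fixed level of a symmetric matrix with independent entries on the vertices and edges of $G$. None of these examples needs a degree bound.

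For the next models we also verify that the variance has linear order.

**Corollary 2.** *Fix $q$, and consider any sequence of connected graphs with no $K_q$ minor and $n\to\infty$. Let the weights or couplings be i.i.d. from a fixed nonconstant law with finite fourth moment. Then $\operatorname{Var}F(V)$ is of order $n$, and (7) holds with Wasserstein error $O\{(\log\log n)^{-1/2}\}$, in each of the following cases.*

*(a) $F$ is the maximum weight of an independent set. The weights are nonnegative, with $0$ in their support.*

*(b) $F$ is the maximum weight of a matching. The edge weights are as in (a), and the degrees are bounded.*

*(c) For a fixed $\beta\in(0,\infty]$,*
$$F(U)=\frac1\beta\log\Big[2^{-|U|}\sum_{\eta\in\{-1,1\}^U}\exp\Big\{\beta\sum_{uv\text{ an edge of }G[U]}J_{uv}\eta_u\eta_v+\beta\sum_{v\in U}h_v\eta_v\Big\}\Big],$$
*interpreted as a limit when $\beta=\infty$. The couplings have unbounded support, and the degrees and the deterministic fields $h_v$ are bounded.*

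## 6. Discussion

For additive functionals, we have determined the separator size at which normality can fail, together with the worst-case rate. The upper bound uses Condition 1 only through Lemma 2, so it applies to any graph with such nested partitions.

Two questions remain. First, for the narrower class of nearest-neighbor spin systems, we locate the threshold only between $\sqrt{m\log\log m}$ and $\sqrt m(\log m)^{1/2+\epsilon}$. Second, our rate is optimal for the class as a whole, and a particular model may converge much faster.

## Supplementary Material

### S1. Proof of Lemma 1

Let $S=S_B$. By Condition 2(b),
$$F(U\setminus S)=F(B\setminus S)+F\{(U\setminus B)\setminus S\}.$$
Restoring the deleted vertices changes each side by at most $\Gamma_B$, which proves the first claim. Minkowski's inequality gives $\|\Gamma_B\|_4\le\tau(B)$. In particular $E\Gamma_B\le\tau(B)$, so $E\{\Gamma_B-\tau(B)\}_+^2\le\operatorname{Var}\Gamma_B\le\tau(B)$. $\square$

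### S2. Proof of Lemma 2

*Step 1: an ordering.* Every nonempty $U$ can be ordered so that, for each initial segment, the edges of $G[U]$ leaving it are covered by at most $6s(|U|)$ vertices. To see this, list a separator first and then the remaining components one after another, each ordered by induction. An initial segment splits at most one component. Since $g$ is nondecreasing, the cover has size at most $(1+6\sqrt{2/3})\,s(|U|)\le6s(|U|)$.

*Step 2: simultaneous bisection.* Let $|B|=2^k$ with $k\ge1$. Put $S=S_B$ and $U=B\cup S$. Since $|S|\le|B|$, we have $|U|\le2^{k+1}$. Order $U$ as in Step 1.

Let $I_0$ be the shortest initial segment containing half of $B$. Move an interval from $I_0$ to $U\setminus I_0$ as follows. If one end can advance toward its final position past a vertex outside $B$, advance it. Otherwise advance both ends, each past a vertex of $B$. The interval always contains half of $B$. Hence, once one end has arrived, only vertices outside $B$ remain for the other to pass, and the process reaches $U\setminus I_0$.

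The number of vertices of $S$ in the interval changes by at most one at each move. It goes from $|S\cap I_0|$ to $|S|-|S\cap I_0|$. So some interval $I$ contains half of $B$ and satisfies
$$\max(|S\cap I|,|S\setminus I|)\le(|S|+1)/2.$$

By Step 1, a set $S'$ of at most $12s(2^{k+1})$ vertices covers the edges between $I$ and $U\setminus I$. Let $I'$ be either of these two sets, and consider an edge leaving $B\cap I'$. If it ends in $U\setminus I'$, it is covered by $S'$. Otherwise it leaves $B$, so it has an endpoint in $S$, and that endpoint lies in $I'$. Therefore
$$\tau(B\cap I')\le\tau(B)/2+13s(2^{k+1}).$$

*Step 3: iteration.* Add isolated vertices until their total with the original vertices is a power of two smaller than $2n$. Bisect repeatedly, starting from the whole vertex set, for which $\tau=0$. If $\tau(B)\le1000s(2^k)$, then both halves of $B$ satisfy
$$\tau\le(950+13\cdot1.9^2)\,s(2^{k-1})\le1000\,s(2^{k-1}).$$
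Discarding the added vertices and any empty blocks gives the partitions. $\square$

### S3. Proof of Lemma 3

Put $\sigma^2=ET^2$. We may assume that $\sigma^2>2r\sqrt\kappa$ and $b<\sigma\sqrt r/24$. Then $ET_i^2<\sigma^2/(2r)$ for every $i$.

Form $r-1$ groups of summands, closing each as soon as its variance reaches $\sigma^2/(2r)$. Each has variance at most $\sigma^2/r$, so the remaining summands form an $r$th group of variance at least $\sigma^2/r$.

Let $X$ be the sum over one group, with variance $u^2\ge\sigma^2/(2r)>\sqrt\kappa$. Then $EX^4\le3u^4+\kappa\le4u^4$. Hölder's inequality gives $E|X|\ge u/2$. Since $X$ is centered,
$$u/4\le EX_+\le u/8+u\,P(X\ge u/8)^{1/2}.$$
Thus $P(X\ge u/8)\ge1/64$. By independence of the groups, $T\ge\sigma\sqrt r/12$ with probability at least $64^{-r}$. Hence $E(|T|-b)_+^2\ge64^{-r}\sigma^2/576$. $\square$

### S4. Proof of Lemma 4

Fix a block $B$. Let $U,U'$ attain the maximum defining $\nu(B)$, and put $D=F(U)-F(U')$. For $A\subseteq B$, define
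$$X_A=D-F(U\setminus A)+F(U'\setminus A).$$
Lemma 1 and Condition 2(a) give
$$|X_A|\le4\Gamma_A,\qquad D-E_AD=X_A-E_AX_A.\tag{9}$$
In particular $\nu(B)\le16\tau(B)^2$. Singletons have $\tau\le1$, so $\nu_0\le16$.

Now let $B\in\mathcal P_k$ be the union of $A_1,\dots,A_l\in\mathcal P_j$. Conditionally on the marks outside $B$, take the orthogonal Hoeffding decomposition [11] with respect to $\omega_{A_1},\dots,\omega_{A_l}$:
$$D-E_BD=\sum_{\emptyset\ne I\subseteq\{1,\dots,l\}}D_I.$$
Then $\nu(B)=\sum_IED_I^2$. Since $U,U'\supseteq A_i$, we also have
$$\sum_I|I|\,ED_I^2=\sum_iE\operatorname{Var}_{A_i}D\le\sum_i\nu(A_i).$$
Put $T_i=D_{\{i\}}$, $T=\sum_iT_i$ and $R=\sum_{|I|\ge2}D_I$. It follows that
$$ER^2\le e(B):=\sum_i\nu(A_i)-\nu(B).\tag{10}$$
Since $\sum_{B\in\mathcal P_k}e(B)=n(\nu_j-\nu_k)$, this proves monotonicity.

We have $T_i=E_{B\setminus A_i}(D-E_{A_i}D)$. So (9), Lemma 1 and Jensen's inequality give
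$$\|T_i\|_4\le8\tau(A_i).\tag{11}$$
Also $T=X_B-E_BX_B-R$, and hence
$$\{|T|-8\tau(B)\}_+\le4\{\Gamma_B-\tau(B)\}_++4E_B\{\Gamma_B-\tau(B)\}_++|R|.$$
By Lemma 1 and (10),
$$E\{|T|-8\tau(B)\}_+^2\le128\tau(B)+2e(B).\tag{12}$$

Given the marks outside $B$, the $T_i$ are independent and centered. Apply Lemma 3 conditionally, with $b=8\tau(B)$. Then take expectations, using Jensen's inequality for the square root. Since $\nu(B)=ET^2+ER^2$, the bounds (10)–(12) yield
$$\nu(B)\le C\Big[r\Big\{\sum_i\tau(A_i)^4\Big\}^{1/2}+\frac{\tau(B)^2}r+64^r\{\tau(B)+e(B)\}\Big].$$

It remains to sum over $B\in\mathcal P_k$. Lemma 2 gives $\sum_B\tau(B)^2\le Cng_k^2$ and $\sum_B\tau(B)\le Cng_k2^{-k/2}$. By the Cauchy–Schwarz inequality,
$$\sum_B\Big\{\sum_i\tau(A_i)^4\Big\}^{1/2}\le C\sqrt{|\mathcal P_k||\mathcal P_j|}\;2^jg_j^2\le Cng_k^2\,2^{-(k-j)/2}.$$
The result follows because $r\le64^r$ and $g_k\ge1$. $\square$

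### S5. Proof of Lemma 5

All $Y_t$, $Z_t$ and $O_t$ are symmetric. Since $|Z_t|\le|Y_t|$, we have $Ee^{\theta Z_t}=E\cosh(\theta Z_t)\le Ee^{\theta Y_t}$. By induction, $Ee^{\theta Y_t}\le e^{\theta^2v_j/2}$ at height $j$, where $v_j=\delta^2N_j$. Chernoff's bound and (6) give
$$EO_t^2\le\int_0^\infty4x\,e^{-(c_j+x)^2/(2v_j)}\,dx\le4v_j(j+2)^{-\lambda/2}.$$

The $N/N_j$ variables $O_t$ at height $j$ are independent. By Minkowski's inequality over heights, both $\sum_tO_t$ and $\sum_t|O_t|$ have standard deviation at most $\epsilon_\lambda\delta\sqrt N$, where
$$\epsilon_\lambda=2\sum_{j\ge0}(j+2)^{-\lambda/4}.$$
Let $S$ be the sum of the inputs and $\xi_N=(|S|-E|S|)/(\delta\sqrt N)$. The difference $S-Z_{\rm root}=\sum_tO_t$ is centered, so
$$\big\|(X-EX)/(\delta\sqrt N)-\xi_N\big\|_2\le2\epsilon_\lambda.$$

The centered normal laws, including the point mass, form a closed set for $d_W$. For $N\ge2$, the variable $\xi_N$ is discrete and nonconstant, so its law lies outside this set. As $N\to\infty$, it converges in $d_W$ to a centered half-normal law, which also lies outside the set. The distances to the set are therefore at least some $c_0>0$, uniformly in $N$. Choose $\lambda$ so that $2\epsilon_\lambda\le c_0/2$. $\square$

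### S6. Proof of Theorem 3

*Step 1: the graph.* Put $\gamma=\rho(n)/4$. For $j\ge0$, let
$$H_j=\big\lfloor\log_2\max\{1,\gamma^2\log(j+2)\}\big\rfloor,\qquad M_j=2^{H_j},\qquad N_j=4^jM_j,\qquad c_j=2^jM_j.$$
Then $H_0=H_1=0$, $H_{j+1}-H_j\in\{0,1\}$, and
$$M_j>\gamma^2\log(j+2)/2,\qquad M_j\le g_j^2/16\quad\text{for }j\le\log_2n.\tag{13}$$
Let $J$ be the largest index with $N_J\le n$, and put $N=N_J$. Then $N\ge4$ and $N>n/8$.

Let $V_0=\{0,\dots,2^J-1\}^2\times\{0,1\}^{H_J}$, with elements $(x,y,z)$. Each *layer*, in which $z$ is fixed, carries the square grid. For $1\le i\le H_J$, let $j_i$ be the least $j$ with $H_j=i$. Join two vertices that differ only in bit $i$ of $z$ whenever $x\equiv2^{j_i-1}\pmod{2^{j_i}}$. This gluing resembles Laakso's construction of metric spaces [15].

Each value of $x$ allows at most one bit to change, so degrees are at most five. Add $n-N$ isolated vertices. If $g\equiv4$, then (13) gives $H_J=0$, and the graph is planar.

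*Step 2: Condition 1.* It suffices to consider $U\subseteq V_0$. Let $m=|U|$, $k=\lfloor\log_2m\rfloor$ and $p=\lfloor\sqrt{m/(4M_k)}\rfloor+1$. Delete from $U$ the least populated residue class of $x$ modulo $p$, and likewise for $y$. By (13), the number of deleted vertices is at most
$$2m/p\le4\sqrt{mM_k}\le s(m).$$

A remaining component uses at most $p-1\le2^k$ consecutive values of each of $x$ and $y$. A bit $i>H_k$ can change only where $x$ is a multiple of $2^k$, and the component meets at most one such value. It therefore meets at most $2M_k$ layers, and has at most $2M_k(p-1)^2\le m/2$ vertices.

*Step 3: isoperimetry in blocks.* A block of height $j$ is obtained by restricting $(x,y)$ to a dyadic square of side $2^j$ and fixing all bits after the first $H_j$. It has $N_j$ vertices. The blocks form a tree in which each internal node has four or eight children.

Suppose that a set $A$ occupies a fraction $\theta$ of a block $B$ of height $j$. We claim that
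$$\#\{\text{edges between }B\cap A\text{ and }B\setminus A\}\ge\tfrac23\,\theta(1-\theta)\,c_j.\tag{14}$$
Choose $(x,y,z)$ and $(x',y',z')$ independently and uniformly in $B$, and join them by the following walk.

1. Move in the first coordinate to the left side of $B$.
2. Sweep to the right side, setting each bit $i\le H_j$ to $z'_i$ at the first opportunity. There is one, since $j_i\le j$.
3. Move back to $x'$.
4. Move in the second coordinate to $y'$.

At any fixed position in each of the first three stages, the pair consisting of the row and the layer is uniform on $c_j$ values. In the last stage, the same holds for $(x',z')$. So each edge is used with probability at most $3/c_j$. The endpoints lie on opposite sides of the cut with probability $2\theta(1-\theta)$, and (14) follows.

*Step 4: a covering bound.* This step is a discrete form of Gustin's boxing inequality [3]. Let $\partial A$ be the set of edges leaving $A\subseteq V_0$, and suppose that $|A|\le N/2$. Call a block *heavy* if $A$ occupies more than half of it.

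The singletons of $A$ are heavy, and $V_0$ is not. So every vertex of $A$ lies in a block that is not heavy but has a heavy child. In such a block $1/16<\theta\le1/2$, and by (14) it contains at least $c_j/26$ edges of $\partial A$. The maximal blocks of this kind are disjoint and contain $A$ in their union. Their capacities thus sum to at most $26|\partial A|$.

For $a\in\mathbb R^{V_0}$, let $Z(a)$ be the root value of (5) on the tree of blocks. Truncation is 1-Lipschitz, so changing $a$ arbitrarily inside one block of height $j$ changes $Z(a)$ by at most $2c_j$. Consequently,
$$|Z(a)-Z(a')|\le52|\partial A|\qquad\text{if }a=a'\text{ outside }A\text{ and }|A|\le N/2.\tag{15}$$

*Step 5: the functional.* Let the marks $a_v$ be independent and uniform on $\{-\delta,\delta\}$, where $\delta=\gamma/\sqrt{2\lambda}$. Define
$$\phi(W)=|Z(a\mathbf 1_W)|-52|\partial W|,\qquad F(U)=\frac1{262}\max_{W\subseteq U\cap V_0}\phi(W).$$
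Condition 2(a) is immediate. Removing one vertex from $W$ changes $\phi(W)$ by at most $2+5\cdot52=262$, which gives Condition 2(c) with $L_v=1$.

For Condition 2(b), let $U_1,U_2\subseteq V_0$ be disjoint with no edge between them. We may assume $|U_2|\le N/2$. For $W_i\subseteq U_i$, we have $|\partial(W_1\cup W_2)|=|\partial W_1|+|\partial W_2|$. So (15) gives $\phi(W_1\cup W_2)\le\phi(W_1)$, and in particular $\phi(W_2)\le\phi(\emptyset)=0$. Hence $F(U_1\cup U_2)=F(U_1)$ and $F(U_2)=0$.

Finally, $\phi(W)\le0$ when $|W|\le N/2$. When $|W|>N/2$, applying (15) to $V_0\setminus W$ gives $\phi(W)\le|Z(a)|=\phi(V_0)$. Thus $F(V)=|Z(a)|/262$. Since $c_j^2=N_jM_j$, condition (6) follows from (13). Lemma 5 and $N>n/8$ complete the proof. $\square$

### S7. Proof of Theorem 4

Constants in this proof may depend on $\epsilon$.

*The graph.* We use a subdivided version of Leiserson's fat tree [17]. Let $b_k$ be the largest power of two not exceeding $2^{k/2}\max\{1,\sqrt{\log(k+2)}\}$. Then $b_0=1$ and $b_{k+1}/b_k\in\{1,2\}$. Put $\ell_k=\lceil2^{k/2}(k+1)^{-1-\epsilon}\rceil$.

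In a complete binary tree of height $K$, replace each node $t$ of height $k$ by the set $V_t=\{(t,i):0\le i<b_k\}$. If $t$ has parent $t^+$, join each $(t^+,i)$ to $(t,i\bmod b_k)$ by a new path with $\ell_k$ edges. Call these paths *links*. Degrees are at most four. Since $\sum_k2^{-k}b_{k+1}\ell_k<\infty$, we have $2^K\le n\le C2^K$.

*Separators.* Let $|U|=m$, and let $G'$ be the union of the links wholly contained in $U$. Every cycle of $G[U]$ lies in $G'$. The graph $G[U]$ has at most $2m$ edges, so at most $\min(b_{k+1},2m/\ell_k)$ links of $G'$ join $V_t$ to $V_{t^+}$. There are none unless $\ell_k\le m$, which forces $k\le C\log2m$. Their number is therefore at most
$$(2mb_{k+1}/\ell_k)^{1/2}\le w:=C\sqrt m(\log2m)^{1/2+\epsilon}.$$

Replace each link of $G'$ by an edge. The resulting graph has a tree decomposition whose bag at $t$ consists of its vertices in $V_t\cup V_{t^+}$, or in $V_t$ at the root. Each bag has at most $6w$ vertices. Subdividing edges and adding edges that lie on no cycle cannot raise the treewidth above $\max(6w,2)$. A graph of treewidth $d$ has a separator of size at most $d+1$ [5], which proves the claim.

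*The optimum.* Put $c_k=b_{k+1}/16$ and $\delta=1/(32\sqrt\lambda)$, so that (6) holds with $N_k=2^k$. Let the fields be independent and uniform on $\{-\delta,\delta\}$ at the leaves, and zero elsewhere. Deleting a vertex changes (8) by at most $\delta+1/2\le1$, so Condition 2 holds.

For a configuration $\eta$, let $x_t$ be its average on $V_t$. The links from $V_t$ to $V_{t^+}$ are distributed evenly over each of these sets. By the triangle inequality, they cost at least $c_k|x_t-x_{t^+}|$. Writing $k(t)$ for the height of $t$, we get
$$F(V)\le\max_{|x_t|\le1}\Big\{\sum_{t\text{ a leaf}}a_tx_t-\sum_{t\ne{\rm root}}c_{k(t)}|x_t-x_{t^+}|\Big\}.$$
For $|x'|\le1$, the notation of (5) gives
$$\max_{|x|\le1}\{Y_tx-c_{k(t)}|x-x'|\}=Z_tx'+|O_t|,$$
and the maximum is attained at $x=x'$ or at $x=\operatorname{sign}Y_t$.

Eliminating variables from the leaves upward shows that the upper bound equals $|Z_{\rm root}|+\sum_t|O_t|$, and that it is attained with every $x_t\in\{-1,1\}$. Assigning the spin $x_t$ to $V_t$ and to the interiors of its upward links achieves this value in (8). So
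$$F(V)=|Z_{\rm root}|+\sum_t|O_t|.$$
Lemma 5 gives $\inf_\sigma d_W\{\widetilde F,\mathcal N(0,\sigma^2)\}\ge c$, and we conclude as in Corollary 1. $\square$

### S8. Proof of Corollary 2

Constants may now depend on the model. In the three cases, take
$$L_v=w_v,\qquad L_v=\sum_{e\ni v}w_e,\qquad L_v=|h_v|+\sum_{e\ni v}|J_e|,$$
where $w$ denotes the weights. Each independent variable enters at most two of the $L_v$. So Condition 2 holds after dividing $F$ by a constant.

By Theorem 2, it remains to prove $\operatorname{Var}F(V)\ge cn$. We use the projection bound $\operatorname{Var}F(V)\ge\sum_\xi\operatorname{Var}E\{F(V)\mid\xi\}$, where $\xi$ ranges over the weights or couplings.

(a) Graphs with no $K_q$ minor have average degree bounded in terms of $q$ [19]. So at least half of the vertices have degree at most some constant. Let $v$ be such a vertex, and let $V'$ be $V$ without $v$ and its neighbors. Then
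$$F(V)=\max\{F(V\setminus\{v\}),\,w_v+F(V')\},\qquad F(V\setminus\{v\})\le F(V')+\sum_{u\sim v}w_u.$$
Choose $\alpha>0$ with $P(w_v\ge2\alpha)>0$. The event $\sum_{u\sim v}w_u\le\alpha$ has probability at least $c$ and is independent of $w_v$. On this event, raising $w_v$ from at most $\alpha$ to at least $2\alpha$ raises $F(V)$ by at least $\alpha$. Off the event, it does not lower $F(V)$. Hence $\operatorname{Var}E\{F(V)\mid w_v\}\ge c$.

(b) The variance argument in (a) applies to the line graph, which has bounded degree and at least $n-1$ vertices.

(c) For an edge $e=uv$, remove the fields at $u$ and $v$ and all other couplings incident to them. This gives
$$\big|F(V)-F(V\setminus\{u,v\})-|J_e|\big|\le\beta^{-1}\log2+|h_u|+|h_v|+\sum_{e'\ne e:\ e'\cap e\ne\emptyset}|J_{e'}|.$$
So $E\{F(V)\mid J_e\}-|J_e|$ stays within $C$ of a constant. Since $J_e$ has unbounded support, $\operatorname{Var}E\{F(V)\mid J_e\}\ge c$. There are at least $n-1$ edges, which completes the proof. $\square$

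## References

1. Aizenman, M. and Wehr, J. (1990). Rounding effects of quenched randomness on first-order phase transitions. *Comm. Math. Phys.* **130**, 489–528.
2. Alon, N., Seymour, P. and Thomas, R. (1990). A separator theorem for nonplanar graphs. *J. Amer. Math. Soc.* **3**, 801–808.
3. Gustin, W. (1960). Boxing inequalities. *J. Math. Mech.* **9**, 229–239.
4. Bhatt, S. N. and Leighton, F. T. (1984). A framework for solving VLSI graph layout problems. *J. Comput. System Sci.* **28**, 300–343.
5. Robertson, N. and Seymour, P. D. (1986). Graph minors. II. Algorithmic aspects of tree-width. *J. Algorithms* **7**, 309–322.
6. Cao, S. (2021). Central limit theorems for combinatorial optimization problems on sparse Erdős–Rényi graphs. *Ann. Appl. Probab.* **31**. arXiv:1905.08366.
7. Chatterjee, S. (2008). A new method of normal approximation. *Ann. Probab.* **36**, 1584–1610.
8. Chatterjee, S. (2018). On the decay of correlations in the random field Ising model. *Comm. Math. Phys.* **362**, 253–267.
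9. Chatterjee, S. (2019). Central limit theorem for the free energy of the random field Ising model. *J. Stat. Phys.* **175**, 185–202.
10. Dario, P., Harel, M. and Peled, R. (2024). Quantitative disorder effects in low-dimensional spin systems. *Comm. Math. Phys.* **405**. arXiv:2101.01711.
11. Efron, B. and Stein, C. (1981). The jackknife estimate of variance. *Ann. Statist.* **9**, 586–596.
12. Goldstein, L. (2010). Bounds on the constant in the mean central limit theorem. *Ann. Probab.* **38**, 1672–1689.
13. Imry, Y. and Ma, S.-K. (1975). Random-field instability of the ordered state of continuous symmetry. *Phys. Rev. Lett.* **35**, 1399–1401.
14. Jing, S., Lam, W.-K. and Sen, A. (2026). Central limit theorem of maximum weight matching on random graphs with prescribed degrees. arXiv:2609.39219.
15. Laakso, T. J. (2000). Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincaré inequality. *Geom. Funct. Anal.* **10**, 111–123.
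16. Lam, W.-K. and Sen, A. (2025). Central limit theorem in disordered monomer-dimer model. *Random Structures Algorithms* **66**. arXiv:2208.02151.
17. Leiserson, C. E. (1985). Fat-trees: universal networks for hardware-efficient supercomputing. *IEEE Trans. Comput.* **C-34**, 892–901.
18. Lipton, R. J. and Tarjan, R. E. (1979). A separator theorem for planar graphs. *SIAM J. Appl. Math.* **36**, 177–189.
19. Mader, W. (1967). Homomorphieeigenschaften und mittlere Kantendichte von Graphen. *Math. Ann.* **174**, 265–268.
20. Mitsche, D. and Penrose, M. D. (2021). Limit theory of combinatorial optimization for random geometric graphs. *Ann. Appl. Probab.* **31**. arXiv:2006.14915.
21. Penrose, M. D. and Yukich, J. E. (2001). Central limit theorems for some graphs in computational geometry. *Ann. Appl. Probab.* **11**, 1005–1041.
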